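\documentclass[12pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\id}{id}

\title{Exponential mixing away from phase coexistence for analytic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
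\maketitle

\begin{abstract}
We prove that, for a real-analytic map of a closed manifold of any dimension, an expanding equilibrium state of a H\"older potential is exponentially mixing up to a period unless its support carries a second equilibrium state. Nothing is assumed on the critical set, on transitivity, on the entropy or on the size of the potential. The same holds for $C^\infty$ maps if the measure gives no mass to hypersurfaces. This proviso cannot be removed: we construct a $C^\infty$ surface map and a smooth potential whose unique equilibrium state is expanding and Bernoulli, but mixes no faster than polynomially. In both positive cases we also show that exponential large deviations are equivalent to exponential tails for a Young tower.
\end{abstract}

\section{Introduction}

For a mixing uniformly expanding map, equilibrium states of H\"older potentials mix exponentially fast. Without uniform expansion, one map can display both fast and slow mixing. The absolutely continuous invariant probability of a Pomeau--Manneville map mixes polynomially \cite{Hu,Sa02}, while potentials close to a constant have a transfer operator with a spectral gap \cite{CV}. Kloeckner \cite{K} bounded explicitly the size of this high-temperature regime, as a step toward locating the frontier between the two behaviors.

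In that example slow mixing has a visible cause. The absolutely continuous measure shares its potential with a second equilibrium state, the Dirac mass at the neutral point. We show that for real-analytic maps, in every dimension and at every temperature, such a coexistence is the only possible cause of slow mixing for an expanding equilibrium state.

\paragraph{Equilibrium states.}
Let $M$ be a closed manifold of dimension $d$, let $f:M\to M$ be $C^\infty$ and let $\varphi:M\to\R$ be H\"older. The \emph{free energy} of an invariant probability $\mu$ is $h(\mu)+\int\varphi\dd\mu$. Its supremum is the \emph{pressure} $P(\varphi)$, and the measures attaining it are the \emph{equilibrium states}. They exist because entropy is upper semicontinuous \cite{Ne}.

We call $\mu$ \emph{expanding} if it is ergodic and all its Lyapunov exponents are positive. It is \emph{exponentially mixing up to a period} if $\mu=\frac1p\sum_{i<p}f^i_*\mu_0$ for some $p\ge1$ and some $f^p$-invariant probability $\mu_0$ with the following property. For each $\alpha\in(0,1]$ there are $C,c>0$ such that
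\[\Big|\int u\cdot v\circ f^{pn}\dd\mu_0-\int u\dd\mu_0\int v\dd\mu_0\Big|\le Ce^{-cn}\|u\|_{C^\alpha}\|v\|_\infty\]
for all $\alpha$-H\"older $u$ and bounded measurable $v$. If $\mu$ is mixing, then $\mu_0=\mu$ and one can take $p=1$.

\paragraph{Analytic maps.}
Our main result is the following (a more precise version is Theorem \ref{theo:tails}).

\begin{theo}\label{theo:analytic}
Let $f$ be a real-analytic map of a closed manifold and let $\mu$ be an expanding equilibrium state of a H\"older potential. If no other equilibrium state is carried by $\supp\mu$, then $\mu$ is exponentially mixing up to a period. Moreover, H\"older observables satisfy the central limit theorem and the almost sure invariance principle.
\end{theo}

The theorem applies in particular to holomorphic self-maps of compact complex manifolds. Uniqueness of the equilibrium state is the typical situation. Indeed, the pressure is convex and Lipschitz on the separable space $C^1(M)$, so by Mazur's theorem it is Gateaux differentiable on a dense $G_\delta$ set, and there the equilibrium state is unique. Pinheiro and Varandas \cite{PV} proved that the equilibrium state is unique and expanding for a large class of strongly transitive maps and potentials. For the analytic maps in their class, Theorem \ref{theo:analytic} supplies the rate of mixing.

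In dimension one the frontier is well understood, see \cite{HK,LRL} and, for intermittent maps, \cite{CRL}. In higher dimension, the results on exponential mixing that we know of assume that the potential is small or that the entropy is large. Examples are \cite{CV} for local diffeomorphisms and \cite{BD} for endomorphisms of $\mathbb{P}^k$. The work closest to ours is that of Delplanque and Li \cite{DL}, who allow arbitrary critical sets. They treat small potentials for $C^\infty$ maps such that
\[h_{\mathrm{top}}(f)>(d-1)\lim_n\tfrac1n\log^+\|Df^n\|_\infty,\]
a strengthening of Buzzi's entropy expansion \cite{Bu06}. For diffeomorphisms, the theory of Buzzi, Crovisier and Sarig on surfaces \cite{BCS} has been extended to higher dimension by Burguet, Liao and Tong \cite{BLT}, again under an entropy gap. Such gaps guarantee that lower-dimensional pieces of the dynamics are negligible. In Theorem \ref{theo:analytic} they need not be: the entropy of $\mu$ can be arbitrarily small, and $\mu$ can live on a proper submanifold.

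\paragraph{Smooth maps.}
For $C^\infty$ maps, only measures that charge hypersurfaces can escape the conclusion, and some do.

\begin{theo}\label{theo:smooth}
Theorem \ref{theo:analytic} holds for $C^\infty$ maps if, for some finite $q\ge1$, the measure $\mu$ gives zero mass to every $C^q$ hypersurface.
\end{theo}

\begin{theo}\label{theo:example}
On every closed surface there are a $C^\infty$ map $f$ and a $C^\infty$ potential with a unique equilibrium state $\mu$, which is expanding and Bernoulli, and two $C^\infty$ functions $u,v$ such that
\[\limsup_{n\to\infty}\ n^9\Big(\int u\cdot v\circ f^n\dd\mu-\int u\dd\mu\int v\dd\mu\Big)>0.\]
\end{theo}

The proof of the positive results has three parts. Section \ref{sec:branches} codes $\mu$ by inverse branches defined on the smallest submanifold that locally contains the dynamics. Section \ref{sec:thin} shows that, inside this submanifold, the near-critical values of any smooth map receive little weight. This replaces the entropy gap. Section \ref{sec:tails} uses Yomdin theory to show that a long branch can be cut in two, unless it repeatedly lands near such values or has atypical statistics.

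Several ideas come from earlier work. The base of our tower is a nice set in the sense of Rivera-Letelier \cite{RL}, built by the argument of Dobbs \cite{Do}; see also \cite{Pi}. The escape argument of Lemma \ref{lemm:graph} is modeled on the decay estimates for self-similar and self-conformal measures \cite{KLW,DFSU}, although our branches are not conformal. Trees of Yomdin charts that distinguish full-dimensional from thin pieces are used in \cite{BB,DL,BLT}. Towers were derived from large deviations in \cite{AFLV}, for absolutely continuous measures and non-degenerate critical sets.

Our rates are not explicit, and we do not treat measures with negative exponents. We do not know whether Theorem \ref{theo:analytic} extends to all hyperbolic equilibrium states.

\section{Inverse branches, towers and reparametrizations}

This section collects the tools we need. We embed $M$ isometrically in a Euclidean space and write $|\sigma|_r$ for the largest supremum norm of the derivatives of orders $1,\dots,r$ of a map $\sigma$. Birkhoff sums are denoted by $S_n$. The positive constants $C,c$ may change from line to line, and $\asymp$ means equality up to a bounded factor.

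\subsection{Inverse branches}

An \emph{inverse branch} of $f^n$ is a smooth map $h$ defined on an open subset of $M$, with $f^n\circ h=\id$. Let $(\hat f,\hat\mu)$ be the natural extension of $(f,\mu)$, whose points are orbits $\hat x=(x_n)_{n\in\mathbb{Z}}$. The next lemma is classical Pesin theory, see \cite{RS,BrD}. We recall why it needs no assumption on the critical set.

\begin{lemm}\label{lemm:pesin}
Let $\mu$ be expanding and let $\chi>0$ be smaller than its exponents. For $\hat\mu$-almost every $\hat x$, some ball centered at $x_0$ carries inverse branches $h_n$ of $f^n$, $n\ge0$, with
\[h_n(x_0)=x_{-n},\qquad f\circ h_{n+1}=h_n,\qquad |h_n|_s\le C_s(\hat x)e^{-\chi n}\quad\text{for all }s\ge1.\]
If $f$ is analytic, the $h_n$ extend in charts holomorphically to a complex ball independent of $n$, with the same bound on the first derivative. Radii and constants are measurable in $\hat x$.
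\end{lemm}

\begin{proof}
The sum of the exponents is $\int\log|\det Df|\dd\mu$ and $Df$ is bounded, so $\log\|Df^{-1}\|$ is integrable. Hence $\|Df(x_{-n})^{-1}\|$ grows subexponentially. Work in a finite atlas, and let $\psi_n$ be the local inverse of $f$ sending $x_{-n+1}$ to $x_{-n}$. By the inverse function theorem, it is defined on a ball (complex if $f$ is analytic) of subexponentially small radius, where its derivatives of each order grow subexponentially.

Fix $\chi'>\chi$ below the exponents, and $0<\eta<\chi/2$. Oseledets' theorem provides Lyapunov norms $\|\cdot\|_n$ at $x_{-n}$, with $\|v\|\le\|v\|_n\le Ce^{\eta n}\|v\|$, for which $D\psi_n(x_{-n+1})$ contracts by $e^{-\chi'}$. On the ball of $\|\cdot\|_{n-1}$-radius $re^{-\chi(n-1)}$, the variation of $D\psi_n$ is $O(re^{2\eta n-\chi n})$. For small $r$, every $\psi_n$ is therefore an $e^{-\chi}$-contraction on this ball. This defines $h_n=\psi_n\circ h_{n-1}$ and settles $s=1$.

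For $s\ge2$, the difference $D^sh_n-D\psi_n\cdot D^sh_{n-1}$ is a sum of terms that each contain at least two derivatives of $h_{n-1}$ of order less than $s$. By induction on $s$ it is $O(e^{2\eta n-2\chi n})$ in the norm $\|\cdot\|_n$. So $e^{\chi n}\|D^sh_n\|_n$ increases by summable amounts.
\end{proof}

\subsection{Full shifts and towers}

Let $\cP$ be a countable alphabet. Let $\Phi:\cP^{\N}\to\R$ have oscillation at most $Ce^{-cl}$ on cylinders with $l\ge1$ letters. Its pressure $P_G(\Phi)$ is the supremum of the pressures of its restrictions to finite alphabets.

\begin{theo}[\cite{Sa99,Sa03,BS}]\label{theo:gibbs}
Assume $P_G(\Phi)<\infty$. Every shift-invariant probability $\nu$ with $\Phi\in L^1(\nu)$ satisfies $h(\nu)+\int\Phi\dd\nu\le P_G(\Phi)$. If equality holds, then $\nu$ is a Gibbs measure: $\nu[\omega_1\dots\omega_l]\asymp\exp(S_l\Phi(\omega)-lP_G(\Phi))$, uniformly in $l$ and $\omega$.
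\end{theo}

Let $R\ge1$ be a $\nu$-integrable integer function of the first letter. The \emph{tower} is $\Delta=\{(\omega,i):0\le i<R(\omega)\}$, with its usual dynamics and with the invariant probability induced by $\nu$. A function on $\Delta$ is H\"older if it is bounded and its values at $(\omega,i)$ and $(\omega',i)$ differ by at most $Ce^{-cl}$ when $\omega,\omega'$ share $l$ initial letters. We say that a measure has \emph{exponential large deviations} for $\psi$ if, for each $\eps>0$, the measure of $\{|S_n\psi/n-\int\psi|>\eps\}$ decays exponentially.

\begin{theo}[\cite{Yo,MN05,MN08}]\label{theo:young}
If $\nu$ is the Gibbs measure of $\Phi$ and $\nu(R=n)$ decays exponentially, then the tower is exponentially mixing up to the period $\gcd R$. Its H\"older functions have exponential large deviations, and satisfy the central limit theorem and the almost sure invariance principle (possibly with zero variance).
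\end{theo}

\subsection{Yomdin's theorem}

Let $B(y,m,\delta)$ be the Bowen ball of points that stay $\delta$-close to the orbit of $y$ at times $0,\dots,m$.

\begin{theo}[\cite{Yom,Gr}; see also \cite{Bu97,Bu06}]\label{theo:yomdin}
Let $f$ be $C^\infty$. Given $k$, $r_0$ and $\eps>0$, there are $r\ge r_0$, $\delta>0$ and $C$ with the following property. For all $m\ge1$, all $y\in M$ and all $C^r$ maps $\sigma:[0,1]^k\to M$ with $|\sigma|_r\le1$, the set $\sigma^{-1}B(y,m,\delta)$ is covered by the images of at most $Ce^{\eps m}$ maps $\tau:[0,1]^k\to[0,1]^k$ of class $C^r$, such that $\Lip\tau\le1$ and $|f^i\circ\sigma\circ\tau|_r\le1$ for $0\le i\le m$.
\end{theo}

Subdividing the cube, and allowing $Ce^{(k+1)\eps m}$ maps, we can improve these bounds to
\begin{equation}\label{eq:yomdin}
\Lip\tau\le e^{-\eps m},\qquad |f^i\circ\sigma\circ\tau|_r\le e^{-\eps m}\quad(0\le i\le m).
\end{equation}

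\subsection{Semi-algebraic sets}

The \emph{complexity} of a semi-algebraic set or function bounds the number and degrees of the polynomials defining it. We use the following standard facts \cite{vdD}. First-order definitions preserve bounded complexity. A set of bounded complexity meets each line in a bounded number of intervals, and its boundary has zero volume. A semi-algebraic function is $C^s$ outside a closed set of zero volume.

Put $Q=[-1,1]$. Thickening in one coordinate at a time, we see that a semi-algebraic subset $E$ of a fixed box of $\R^j$ satisfies
\begin{equation}\label{eq:thick}
\vol(E+\eta Q^j)\le\vol E+C\eta\qquad(0<\eta\le1),
\end{equation}
where $C$ depends on the complexity of $E$.

\begin{lemm}\label{lemm:regular}
Let $\psi:Q^j\to Q$ be semi-algebraic, and let $s,T\ge1$. There is a semi-algebraic set $E\subset Q^j$ of volume at most $C/T$ such that, for $x\in Q^j\setminus E$, the function $\psi$ is defined and $C^s$ on $x+T^{-1}Q^j$, with partial derivatives of order at most $s$ bounded by $T^s$. The constant $C$ and the complexity of $E$ depend only on $j$, $s$ and the complexity of $\psi$.
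\end{lemm}

\begin{proof}
A semi-algebraic function bounded by $T_0$ has boundedly many intervals of monotonicity on each line. Each of its partial derivatives thus has $L^1$ norm at most $CT_0$, and is bounded by $TT_0$ outside a set of volume $C/T$. Replace this derivative by $0$ where it is undefined or exceeds $TT_0$, and repeat the argument $s$ times. It follows that, outside a set of volume $C/T$, the function $\psi$ is locally $C^s$ with the required bounds. Add $\partial Q^j$ to this set and thicken it using \eqref{eq:thick}.
\end{proof}

\section{Return branches on a minimal submanifold}\label{sec:branches}

Until the end of Section \ref{sec:tails}, $\mu$ is an expanding equilibrium state of $\varphi$, and we are in one of two cases:
\begin{itemize}
\item[(A)] $f$ is analytic;
\item[(B)] $f$ is $C^\infty$ and $\mu$ gives zero mass to all $C^q$ hypersurfaces.
\end{itemize}
We assume that $\mu$ has no atom, since otherwise it is a periodic orbit and the conclusions of Theorems \ref{theo:analytic} and \ref{theo:smooth} are trivial. We normalize $P(\varphi)=0$, and fix $\chi\le1$ as in Lemma \ref{lemm:pesin}.

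\subsection{The submanifold}

Choose a coordinate ball $B$ and a set $\cK$ with $\hat\mu(\cK)>0$ such that, for $\hat x\in\cK$, the point $x_0$ lies in $B$ and the branches $h_n$ are defined on $B$, with constants $C_s$ independent of $\hat x$. In case (A) we also require them to extend to a fixed complex neighborhood of $B$.

Let $J$ be the set of $z\in B$ such that every neighborhood of $z$ contains $h(B)$ for some inverse branch $h$ defined on $B$. It has three properties.
\begin{itemize}
\item[(J1)] If $y\in B$, $f^ny\in J$ and $\det Df^n(y)\ne0$, then $y\in J$.
\item[(J2)] We have $x_0\in J$ for almost every $\hat x\in\cK$. In particular $\mu(J)>0$.
\item[(J3)] If a nonempty relatively open subset of $J$ lies in a submanifold, analytic in case (A) or $C^q$ in case (B), then all of $J$ lies in a submanifold of the same dimension and regularity.
\end{itemize}
For (J1), compose with the local inverse of $f^n$. For (J2), use Poincar\'e recurrence to $\cK$ and Lemma \ref{lemm:pesin}. For (J3), suppose that $\varnothing\ne J\cap O\subset V_1$ with $O\subset B$ open, and take $h$ with $h(B)\subset O$. By (J1) we have $h(J)\subset J\cap O$, so $J\subset h^{-1}(V_1)$.

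In case (A), let $V\subset B$ be an embedded analytic submanifold containing $J$, of least possible dimension $k$. Since $\mu$ has no atom, $k\ge1$. In case (B), put $V=B$ and $k=d$.

\begin{lemm}\label{lemm:unique}
Let $G$ be a function on a connected open subset $O$ of $V$, which vanishes on a nonempty relatively open subset $J'\subset O$ of $J$. In case \textup{(A)}, if $G$ is analytic then $G=0$. In case \textup{(B)}, if $G$ is $C^{s+q}$ then its derivatives of order at most $s$ vanish on $J'$.
\end{lemm}

\begin{proof}
Otherwise some partial derivative $G'$ of $G$ (possibly $G$ itself) vanishes on $J'$ and has nonzero gradient at a point of $J'$. Near this point, $J$ lies in the hypersurface $\{G'=0\}$ of $V$, which is analytic in case (A) and $C^q$ in case (B). By (J3), this contradicts the minimality of $k$ in case (A), and $\mu(J)>0$ in case (B).
\end{proof}

Choose a non-periodic point $z_0\in J$ in the support of the image of $\hat\mu|_{\cK}$ under $\hat x\mapsto x_0$. Take coordinates centered at $z_0=0$, analytic in case (A), in which $V=\R^k\times\{0\}$. Modify the Riemannian metric so that it is Euclidean near $0$. There is $C_0\ge1$ such that, for $\hat x\in\cK$, each $h_n$ is $C_0e^{-\chi n}$-Lipschitz near $0$. In case (A) we take $C_0$ so that this also holds in complex coordinates when $x_{-n}$ is near $0$. Fix $n_0$ with $C_0e^{-\chi n_0/2}\le1/100$.

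Let $B_r$ be the ball of radius $r$ centered at $0$. After multiplying the coordinates and the metric by a large constant, all of the above holds on $B_3\subset B$, and
\[f^i(B_3)\cap B_3=\varnothing\qquad\text{for }0<i<n_0.\]
Put $U_r=B_r\cap V$, $U=U_1$ and $D=U_{1/10}$. Fix $\Lambda\ge1$ with $\Lip f\le e^\Lambda$.

The set $\cK_0=\{\hat x\in\cK:x_0\in B_{1/20}\}$ has positive measure. If $\hat x$ and $\hat f^n\hat x$ belong to $\cK_0$ with $n\ge1$, we call the inverse branch $h$ of $f^n$ that sends $x_n$ to $x_0$ a \emph{Pesin branch}. As $n\ge n_0$, it is $\frac1{100}$-Lipschitz and maps $B_2$ into $B_{1/10}$. In case (A) the same holds for the complex balls. By (J1) and Lemma \ref{lemm:unique}, applied to the last $d-k$ coordinates, $h(U)\subset D$. A Pesin branch factors into Pesin branches at each intermediate visit to $\cK_0$.

\subsection{A free semigroup}

A \emph{branch} of length $|g|=n\ge1$ is a $C^1$ map $g:U\to U$ with $f^n\circ g=\id$. It is a diffeomorphism onto an open subset of $U$ and is as regular as $f$. Two branches of the same length that take a common value are equal, because their coincidence set is nonempty, open and closed. We write $g^{[i]}=f^{n-i}\circ g$ for the last $i$ steps of $g$.

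\begin{defi}
For $0<\gamma\le\chi/2$, let $\cG_\gamma$ be the set of branches $g$, of any length $n$, such that:
\begin{itemize}
\item[(G1)] $(\det Df^n)\circ g$ is not identically zero;
\item[(G2)] $\Lip g^{[i]}\le C_0e^{-\gamma i}$ for $0\le i\le n$;
\item[(G3)] $\Lip g^{[i]}\le e^{-\gamma i}/100$ whenever $1\le i\le n$ and $g^{[i]}(U)$ meets $B_1$.
\end{itemize}
\end{defi}

We allow $f^n$ to have critical points along $g(U)$: only its restriction to $V$ is inverted.

\begin{lemm}\label{lemm:suffix}
The set $\cG_\gamma$ is closed under composition and contains the restrictions to $U$ of the Pesin branches. If $g\in\cG_\gamma$, $i\ge1$ and $g^{[i]}(U)$ meets $B_{1/2}$, then $g^{[i]}\in\cG_\gamma$.
\end{lemm}

\begin{proof}
Conditions (G2) and (G3) pass to compositions because $\Lip g\le e^{-\gamma|g|}/100$. Condition (G1) is automatic in case (B), and passes to compositions by analyticity in case (A). If $h$ is a Pesin branch and $h^{[i]}(U)$ meets $B_1$ with $i\ge1$, then $i\ge n_0$, which gives (G3).

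For the last claim, (G3) gives $g^{[i]}(U)\subset B_1$, and the three conditions are inherited. It remains to see, in case (A), that $g^{[i]}$ takes its values in $V$. By (G1) and Lemma \ref{lemm:unique}, $(\det Df^n)\circ g$ is nonzero on a nonempty relatively open subset $J'$ of $J\cap U$. By (J1), $g^{[i]}(J')\subset J\subset V$. Apply Lemma \ref{lemm:unique} to the last $d-k$ coordinates of $g^{[i]}$.
\end{proof}

We deduce a factorization property. Let $g,g'\in\cG_\gamma$ satisfy $|g|\le|g'|$ and $g(y)=g'(y')$ with $y\in U_{1/2}$. Then
\begin{equation}\label{eq:factor}
g'=g,\qquad\text{or}\qquad g'=g\circ g''\ \text{ with }g''\in\cG_\gamma\text{ and }g''(y')=y.
\end{equation}
Indeed, if $|g|<|g'|$ one takes $g''=f^{|g|}\circ g'$.

Let $W$ be the connected component containing $D$ of the open set $D\cup\bigcup_{g\in\cG_\gamma}g(D)$.

\begin{lemm}\label{lemm:nice}
We have $W\subset U_{1/5}$. If $g\in\cG_\gamma$ and $g(W)$ meets $W$, then $g(W)\subset W$.
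\end{lemm}

\begin{proof}
The second claim holds because $g(W)$ is a connected subset of the above union. For the first, we show by induction on $N$ that any connected union of $D$ and $N$ sets $g(D)$ lies in $U_{1/5}$.

Let $E$ be a component of the union of these $N$ sets. It meets $D$. List the sets composing it as $g_1(D),g_2(D),\dots$, so that $g_1$ has minimal length and each set meets the union of the preceding ones. Suppose that the union of the first $j$ sets is $g_1(E_j)$, where $E_j$ is a connected union of $D$ and at most $j-1$ sets $g(D)$. This is true for $j=1$. By the induction hypothesis $E_j\subset U_{1/5}$, so \eqref{eq:factor} gives the same description for $j+1$. In the end $E\subset g_1(U_{1/5})$. Thus $E$ has diameter at most $1/250$, and $E\subset U_{1/5}$.
\end{proof}

Let $\cS=\{g\in\cG_\gamma:g(W)\subset W\}$. It contains the Pesin branches. Let $\cP$ be the set of \emph{primitive} elements of $\cS$, those that are not a composition of two elements of $\cS$. By \eqref{eq:factor} and Lemma \ref{lemm:nice}, the sets $g(W)$, $g\in\cP$, are pairwise disjoint. Hence each $g\in\cS$ is a word in the alphabet $\cP$ in exactly one way, and defines a cylinder $[g]\subset\cP^{\N}$. We keep the word \emph{length} for $|g|$, as opposed to the number of letters.

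\subsection{Lifting the equilibrium state}

Define the weight $w(g)=\exp S_{|g|}\varphi(g(0))$. By (G2), for every H\"older $\psi$ the oscillation of $(S_{|g|}\psi)\circ g$ on $U$ is bounded independently of $g\in\cG_\gamma$. In particular $w(g\circ g')\asymp w(g)w(g')$. For $\omega\in\cP^{\N}$ put
\[\pi(\omega)=\lim_l\omega_1\circ\dots\circ\omega_l(0),\qquad R(\omega)=|\omega_1|,\qquad\Phi(\omega)=S_{R(\omega)}\varphi(\pi\omega).\]
The map $\Pi(\omega,i)=f^i(\pi\omega)$ semiconjugates the tower $\Delta$ to $f$. By (G2) and (G3), $\Phi$ has the regularity required in Theorem \ref{theo:gibbs}, and $\Pi$ pulls H\"older functions back to H\"older functions.

Let $\mathcal A\subset\cS$ be a finite set of branches of the same length $n$. The compact sets $g(\overline W)\subset\overline W$, $g\in\mathcal A$, are disjoint. So $f^n$ acts on $\pi(\mathcal A^{\N})$ as a full shift. Take the Bernoulli measure with probabilities proportional to $w$, and average its first $n$ images under $f$. This gives an invariant probability $\mu_{\mathcal A}$ with
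\begin{equation}\label{eq:horseshoe}
h(\mu_{\mathcal A})+\int\varphi\dd\mu_{\mathcal A}\ge\frac1n\Big(\log\sum_{g\in\mathcal A}w(g)-C\Big).
\end{equation}
Since $P(\varphi)=0$, it follows that
\begin{equation}\label{eq:total}
\sum_{g\in\cS,\ |g|=n}w(g)\le C\qquad\text{for all }n.
\end{equation}
These sums are finite sums, because $w(g)\ge e^{-n\|\varphi\|_\infty}$.

\begin{prop}\label{prop:lift}
The potential $\Phi$ has a Gibbs measure $\nu$, with $\nu[g]\asymp w(g)$ for $g\in\cS$ and $\int R\dd\nu<\infty$, whose tower measure is mapped to $\mu$ by $\Pi$. In particular $\pi_*\nu\le C\mu$, and every $\mu_{\mathcal A}$ is carried by $\supp\mu$.
\end{prop}

\begin{proof}
By \eqref{eq:total}, the words with $l$ letters from a given finite alphabet have total weight $O(l)$. Hence $P_G(\Phi)\le0$.

Almost every $\hat x$ visits $\cK_0$ infinitely often in the past and in the future. Consecutive visits define Pesin branches, which we factor into primitives. We obtain a bi-infinite sequence of letters laid out along the time axis. If a letter starts at time $t$, then by contraction $x_t$ is the image under $\pi$ of the sequence starting there. This defines an equivariant measurable map from the natural extension to $\Delta$, whose composition with $\Pi$ is $\hat x\mapsto x_0$.

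The image of $\hat\mu$ is an invariant probability on $\Delta$. It projects to $\mu$, so its entropy is at least $h(\mu)$. Let $\nu$ be its normalized restriction to the base. By the formulas of Kac and Abramov, $R$ is $\nu$-integrable and
\[h(\nu)+\int\Phi\dd\nu\ge\Big(h(\mu)+\int\varphi\dd\mu\Big)\int R\dd\nu=0.\]
By Theorem \ref{theo:gibbs}, $P_G(\Phi)=0$ and $\nu$ is Gibbs. In particular $\nu$ has full support, which gives the last claim.
\end{proof}

\section{Thin sets have small weight}\label{sec:thin}

Put $\beta=\hat\mu(\cK_0)/2$. By the ergodic theorem there are $t_0$ and a set $\cK_1\subset\cK_0$ of positive measure whose points visit $\cK_0$ at least $\beta t$ times during $(0,t]$, for all $t\ge t_0$. Let $\Omega_m$ be the set of Pesin branches of length $m$ defined by points of $\cK_1\cap\hat f^{-m}\cK_0$, and let
\[\lambda_m=\sum_{h\in\Omega_m}w(h)\,\delta_{h(0)}.\]
These measures on $D\subset\R^k$ do not depend on $\gamma$. By \eqref{eq:total}, their masses are bounded. For $\sigma:[0,1]^k\to\R^k$, consider the set of boundary values and near-critical values
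\[\Sigma_\rho(\sigma)=\sigma\big(\partial[0,1]^k\cup\{|\det D\sigma|\le\rho\}\big).\]

\begin{theo}\label{theo:sard}
There are $r_0$, $c_*>0$ and $C$ such that, for all $m$, all $\rho\in[e^{-m},1]$ and all $\sigma$ with $|\sigma|_{r_0}\le1$,
\[\lambda_m\{x:\operatorname{dist}(x,\Sigma_\rho(\sigma))\le\rho\}\le C\rho^{c_*}.\]
\end{theo}

In the proof we use the objects $W,\cS,\cP,\nu$ associated with $\gamma=\chi/2$. The first lemma says that a function which is small on $J$ is strongly contracted by composition with Pesin branches.

\begin{lemm}\label{lemm:alternative}
For every $H>0$ there are $N\ge1$, $\eta>0$ and a normed space of functions on $U$ with the following properties. The space contains the polynomials, and its norm dominates the $C^1$ norm on $U_{1/2}$ up to a constant. For every $G$ in it and every Pesin branch $h$ of length at least $N$, we have $\|G\circ h\|\le\|G\|$ and
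\[\sup_{J\cap D}|G|\le\eta\|G\|\quad\Longrightarrow\quad\|G\circ h\|\le e^{-HN}\|G\|.\]
\end{lemm}

\begin{proof}
In case (A), take $N=1$ and the bounded holomorphic functions on the unit ball of $\mathbb{C}^k$, with the supremum norm. Pesin branches map this ball into the ball of radius $1/10$. Suppose that $\|G_i\|\le1$ and $\sup_{J\cap D}|G_i|\to0$. By Montel's theorem and Lemma \ref{lemm:unique}, $G_i\to0$ uniformly on the smaller ball. The existence of $\eta$ follows.

In case (B), choose $s$ with $s\chi\ge2H$. Let $\|G\|$ be the largest supremum norm on $U$ of the derivatives of $G$ of orders $0,\dots,s+q$. Since $|h|_{s+q}\le Ce^{-\chi|h|}$, we have $\|G\circ h\|\le\|G\|$ when $|h|$ is large. By Ascoli's theorem and Lemma \ref{lemm:unique}, for each $\eta'>0$ there is $\eta$ such that $\sup_{J\cap D}|G|\le\eta\|G\|$ forces the derivatives of order less than $s$ to be at most $\eta'\|G\|$ on $J\cap D$. Taylor's formula at $h(0)\in J\cap D$ then bounds the derivatives of order $l<s$ on $h(U)$ by $C(\eta'+e^{-(s-l)\chi|h|})\|G\|$. In the chain rule, a derivative of $G$ of order $l$ is multiplied by $l$ derivatives of $h$. Therefore
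\[\|G\circ h\|\le C(\eta'+e^{-s\chi|h|})\|G\|.\]
Take $N$ large, then $\eta'$ small.
\end{proof}

In the next two lemmas it is essential that the exponent does not depend on the degree or the complexity.

\begin{lemm}\label{lemm:graph}
There is $c_1>0$ such that, for each $s$, the following holds with a constant $C$ depending on $s$. If $0\le t\le m/2$ and $F$ is a polynomial on $\R^k$ of degree at most $s$, with coefficients bounded by $e^t$ and $|\nabla F|\ge1$ everywhere, then
\[\lambda_m\{|F|\le e^{-2\Lambda t}\}\le Ce^{-c_1t}.\]
\end{lemm}

\begin{proof}
We may assume that $t$ is large in terms of $s$. Apply Lemma \ref{lemm:alternative} with $H=5(\Lambda+1)/\beta$.

\emph{Step 1: a finite list of test branches.}
Let $z\in J\cap D$, and let $h'$ be an inverse branch on $B$ whose image lies in a small neighborhood of $z$. By (J1) and Lemma \ref{lemm:unique}, $h'(U)\subset D$. If $h$ is a long enough Pesin branch, then $h'\circ h$ satisfies (G1)--(G3) because $\gamma<\chi$, so it belongs to $\cS$. Thus $z$ has arbitrarily small neighborhoods containing a set $v(W)$ with $v\in\cS$. Since $J\cap D$ is totally bounded, there is a finite set $\cV\subset\cS$ such that
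\begin{equation}\label{eq:list}
\sup_{J\cap D}|G|>\eta\|G\|\quad\Longrightarrow\quad|G|\ge\tfrac\eta2\|G\|\ \text{ on }v(W)\text{ for some }v\in\cV.
\end{equation}
Call a word $u$ (possibly empty) \emph{ripe} if $|F|>e^{-2\Lambda t}$ on $u\circ v(W)$ for some $v\in\cV$, and fix one such $v=v(u)$.

\emph{Step 2: every $h\in\Omega_m$ has many ripe prefixes.}
Cut $h$ at every $N$-th visit to $\cK_0$, up to time $t$. This gives prefixes $u_0=\id,u_1,\dots,u_L$ of length at most $t$, with $L\ge\beta t/N-1$. Each is obtained from the preceding one by composing with a Pesin branch of length at least $N$. The sequence $\|F\circ u_j\|$ is non-increasing and starts below $Ce^t$. It stays above $ce^{-\Lambda t}$, because $\|(Du_j)^{-1}\|\le e^{\Lambda t}$ and $|\nabla F|\ge1$. The number of steps at which it drops by a factor $e^{-HN}$ is therefore at most
\[\frac{(\Lambda+1)t+C}{HN}\le\frac{\beta t}{4N}.\]
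At every other step $j$, Lemma \ref{lemm:alternative} and \eqref{eq:list} give $v\in\cV$ such that $|F\circ u_j|\ge ce^{-\Lambda t}>e^{-2\Lambda t}$ on $v(W)$. So $h$ has at least $\beta t/(2N)$ ripe prefixes of length at most $t$.

\emph{Step 3: escape.}
Let $\ell$ be the largest number of letters of an element of $\cV$. Given $\omega\in\cP^{\N}$, its first \emph{trial} is its first ripe prefix. Each later trial is the first ripe prefix having at least $\ell$ more letters than the previous trial. The trial $u$ \emph{succeeds} if $\omega\in[u\circ v(u)]$. The word $u$ determines the outcome of the earlier trials. By the Gibbs property, the $\nu$-probability of success conditionally on $[u]$ is at least some $p_0\in(0,1)$, which depends only on $\cV$.

Let $h\in\Omega_m$ satisfy $|F(h(0))|\le e^{-2\Lambda t}$, and let $\omega\in[h]$. By Step 2, $\omega$ has at least $\beta t/(2N\ell)$ trials of length at most $t$. They all fail. Indeed, after a success, $u\circ v(u)$ would be a prefix of $\omega$ of length at most $m$, hence a prefix of $h$, and $h(0)$ would lie in $u\circ v(u)(W)$. The cylinders $[h]$ are disjoint and $w(h)\le C\nu[h]$. The total weight of these $h$ is thus at most $C(1-p_0)^{\beta t/(2N\ell)}$, and none of $p_0,\beta,N,\ell$ depends on $s$.
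\end{proof}

\begin{lemm}\label{lemm:semialg}
There is $c_2>0$ such that $\lambda_m(E)\le C\rho^{c_2}$ whenever $\rho\ge e^{-m}$ and $E\subset Q^k$ is semi-algebraic of volume at most $\rho$. The constant $C$ depends on the complexity of $E$, but $c_2$ does not.
\end{lemm}

\begin{proof}
We prove by induction on $i$ the same bound for $\lambda_m(E\times Q^{k-i})$, where $E\subset Q^i$ has $i$-dimensional volume at most $\rho$. We may always assume that $\rho$ is small. For $i=0$ the set $E$ is then empty.

Let $i\ge1$ and write points of $Q^i$ as $(x',x_i)$. Let $E'$ be the set of $x'$ whose fiber in $E$ contains an interval of length $\rho^{1/2}$. Its volume is at most $\rho^{1/2}$, so the induction hypothesis applies to it. The remaining part of $E$ lies in boundedly many sets $\{|x_i-\psi(x')|\le\rho^{1/2}\}$, where the functions $\psi:Q^{i-1}\to Q$ list the endpoints of the fibers and have bounded complexity. Fix one of them.

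Choose $s$, and then $\zeta>0$, such that
\[k\zeta+\frac k{2s}\le\frac{c_1}{10\Lambda},\qquad s\zeta\le\frac1{10\Lambda}.\]
These numbers do not depend on the complexity. Apply Lemma \ref{lemm:regular} with $T=\rho^{-\zeta}$. The exceptional set has volume at most $C\rho^\zeta$, so the induction hypothesis applies to it too. Cover its complement by at most $C\rho^{-k\zeta-k/(2s)}$ cubes of half-side $\rho^{1/(2s)}/T$, centered in this complement. On each cube, $\psi$ is within $C\rho^{1/2}$ of a Taylor polynomial $\psi_0$ of degree less than $s$, whose coefficients are at most $CT^s$.

Apply Lemma \ref{lemm:graph} to $F=x_i-\psi_0(x')$ with $t=\log(1/\rho)/(5\Lambda)$. This is allowed, since $t\le m/2$ and $CT^s\le e^t$. As $C\rho^{1/2}\le\rho^{2/5}=e^{-2\Lambda t}$, each cube contributes at most $C\rho^{c_1/(5\Lambda)}$. The total is at most $C\rho^{c_1/(10\Lambda)}$, which completes the induction.
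\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:sard}]
Choose $r_0$ with $k/(r_0-1)\le c_2/2$. Divide $[0,1]^k$ into at most $C\rho^{-c_2/2}$ cubes of side at most $\rho^{1/(r_0-1)}$. On each such cube $I$, the map $\sigma$ is within $C\rho$, in $C^1$ norm, of a polynomial map $\sigma_I$ of degree less than $r_0$. The $\rho$-neighborhood of $\Sigma_\rho(\sigma)$ is therefore contained in the union of the sets
\[\sigma_I\big(\partial I\cup\{t\in I:|\det D\sigma_I(t)|\le C\rho\}\big)+C\rho\,Q^k.\]
They are semi-algebraic of bounded complexity. By the area formula and \eqref{eq:thick}, their volumes are at most $C\rho$. Lemma \ref{lemm:semialg} gives the result with $c_*=c_2/2$.
\end{proof}

\section{Exponential tails}\label{sec:tails}

We can now state the general form of our positive results.

\begin{theo}\label{theo:tails}
In cases \textup{(A)} and \textup{(B)}, one can choose $\gamma$ so that the tower of Proposition \ref{prop:lift} has the following properties.
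\begin{enumerate}
\item There are a Lipschitz function $\psi$ and a number $b'<\int\psi\dd\mu$ such that
\[\nu(R=n)\le Ce^{-cn}+C\mu\{S_n\psi\le b'n\}.\]
\item The sequence $\nu(R=n)$ decays exponentially if and only if $\mu$ has exponential large deviations for all continuous functions.
\item It decays exponentially if $\supp\mu$ carries no equilibrium state other than $\mu$.
\end{enumerate}
\end{theo}

The main step is the following estimate, which does not use uniqueness.

\begin{prop}\label{prop:main}
There are $\gamma$, a Lipschitz function $\psi$ and $b<\int\psi\dd\mu$ such that the branches $g\in\cP$ of length $n$ with $S_n\psi(g(0))\ge bn$ have total weight at most $Ce^{-cn}$.
\end{prop}

\begin{proof}
\emph{Step 1: constants.}
Put $\kappa=\hat\mu(\cK_0)\hat\mu(\cK_1)/2$, and choose $\eps\in(0,\chi/4]$ with
\begin{equation}\label{eq:eps}
(k+4)\eps\le\kappa c_*\chi/8.
\end{equation}
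We take $\gamma=\eps$. Let $r\ge r_0$ and $\delta$ be given by Theorem \ref{theo:yomdin}. Decrease $\delta$ so that $\varphi$ oscillates by at most $\eps$ on balls of radius $\delta$. By ergodicity there are arbitrarily large $m$ with $\hat\mu(\cK_1\cap\hat f^{-m}\cK_0)>\kappa$. We fix such an $m$, large enough for the estimates below, and put $\rho=e^{-\chi m/2}$. In this proof, constants written $C$ do not depend on $m$, and those written $C(m)$ may.

Consider the open subsets of $M$
\[A=\bigcup_{h\in\Omega_m}h(B_{1/20}),\qquad A'=\bigcup_{h\in\Omega_m}h(B_{1/10}).\]
We have $\mu(A)>\kappa$ and $\overline A\subset A'$. Choose a Lipschitz $\psi$ with $\one_A\le\psi\le\one_{A'}$, and put $b=3\kappa/4$.

Let $n$ be large, let $g$ be as in the statement, and let $x\in g(W)$. By bounded distortion, $f^jx\in A'$ for at least $\kappa n/2$ times $j<n-m$. Hence there are a residue $a\in\{0,\dots,m-1\}$ and a set $I$ of at least $\kappa n/(2m)$ integers $l\ge0$ such that
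\begin{equation}\label{eq:visits}
a+lm<n-m\quad\text{and}\quad f^{a+lm}x\in A'\qquad\text{for all }l\in I.
\end{equation}
There are at most $m2^{n/m}$ pairs $(a,I)$. Fix one, and let $X$ be the set of points satisfying \eqref{eq:visits} that lie in $g(W)$ for some $g\in\cP$ of length $n$. Let $L$ be the integer with $n-m\le a+Lm<n$.

\emph{Step 2: charts.}
A \emph{chart of level $l$} is a $C^r$ map $\Theta:[0,1]^k\to U$ such that, with $j=a+lm$,
\begin{equation}\label{eq:chart}
|f^j\circ\Theta|_r\le e^{-\eps m},\qquad\Lip(f^i\circ\Theta)\le e^{-\eps(j-i)}\quad(0\le i\le j).
\end{equation}
The set $W$ is covered by $C(m)$ affine charts of level $0$. If $\Theta$ has level $l$, and $\tau$ satisfies \eqref{eq:yomdin} for $\sigma=f^j\circ\Theta$, then $\Theta\circ\tau$ has level $l+1$.

We claim that, for every chart $\Theta$ of level $l<L$, the set $f^j(X\cap\Theta([0,1]^k))$ can be covered by Bowen balls $B(y,m,\delta)$ with
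\begin{equation}\label{eq:cover}
\sum_ye^{S_m\varphi(y)}\le\begin{cases}Ce^{\eps m}&\text{if }l\notin I,\\ C\rho^{c_*}&\text{if }l\in I.\end{cases}
\end{equation}
If $l\notin I$, we use a maximal $(m,\delta)$-separated subset of $M$ and the equality $P(\varphi)=0$.

\emph{Step 3: the case $l\in I$.}
Put $\sigma=f^j\circ\Theta$ and let $x=\Theta(t)\in X$. Write $x=g(y)$, with $g$ primitive of length $n$ and $y\in W$. There is $h\in\Omega_m$ with $f^jx\in h(B_{1/10})$, so both $f^jx$ and $f^{j+m}x$ lie in $B_{1/10}$. By Lemma \ref{lemm:suffix}, the maps $f^j\circ g$ and $g''=f^{j+m}\circ g$ belong to $\cG_\gamma$. In particular $g''(y)\in D$ and $f^jx=h(g''(y))$.

We first check that $\sigma$ takes its values in $V$. This is only an issue in case (A). By \eqref{eq:chart}, the image of $\sigma$ lies in $B_1$. So the image of $\Theta$ lies in the connected component of $x$ in $U\cap f^{-j}(B_1)$. On this component the last $d-k$ coordinates of $f^j$ are analytic. They vanish on the open set $g(U)\ni x$, hence identically. We can thus regard $\sigma$ as a map to $\R^k$, and $|\sigma|_{r_0}\le1$ because $m$ is large.

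We now show that
\begin{equation}\label{eq:near}
\operatorname{dist}(h(0),\Sigma_\rho(\sigma))\le\rho.
\end{equation}
Suppose not, and let $O$ be the open ball of radius $\rho$ centered at $h(0)$ in $\R^k$. Then $\sigma:\sigma^{-1}(O)\to O$ is a proper local diffeomorphism, hence a trivial covering. Since $\|D\sigma\|\le1$ and $|\det D\sigma|>\rho$ there, its sections are $\rho^{-1}$-Lipschitz. We have $h(U)\subset O$, because $C_0e^{-\chi m}<\rho$. Let $\varsigma$ be the section with $\varsigma(f^jx)=t$, and define
\[g'=\Theta\circ\varsigma\circ h:U\to U.\]
This is a branch of length $j+m$, and $g'(g''(y))=x=g(y)$. Therefore $g=g'\circ g''$, and $g'$ inherits (G1) from $g$. For $i\le m$ we have $g'^{[i]}=h^{[i]}$. For $m<i\le j+m$, \eqref{eq:chart} gives
\[\Lip g'^{[i]}\le e^{-\eps(i-m)}\rho^{-1}C_0e^{-\chi m}\le C_0e^{-\chi m/4}e^{-\eps i}\le e^{-\gamma i}/100.\]
So $g'\in\cG_\gamma$. The points $y$, $g''(y)$ and $x$ all lie in $W$, so $g'$ and $g''$ belong to $\cS$ by Lemma \ref{lemm:nice}. This contradicts the primitivity of $g$, and proves \eqref{eq:near}.

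By Theorem \ref{theo:sard}, the branches $h\in\Omega_m$ satisfying \eqref{eq:near} have total weight at most $C\rho^{c_*}$. Each set $h(B_{1/10})$ is covered by $C$ Bowen balls, centered at the images under $h$ of a fine enough net of $B_{1/10}$. At these centers $e^{S_m\varphi}\le Cw(h)$. This proves \eqref{eq:cover}.

\emph{Step 4: counting.}
We build a tree of weighted charts, giving weight $1$ to the initial charts of level $0$. For each chart $\Theta$ of level $l<L$ and each Bowen ball $B(y,m,\delta)$ in \eqref{eq:cover}, Theorem \ref{theo:yomdin} and \eqref{eq:yomdin} provide at most $Ce^{(k+1)\eps m}$ children $\Theta\circ\tau$. We give each of them the weight of $\Theta$ multiplied by $e^{\eps m}e^{S_m\varphi(y)}$. Every $x\in X$ then lies in the image of a chart of level $L$ whose weight is at least $e^{S_n\varphi(x)}/C(m)$.

From one level to the next, the total weight is multiplied by at most $Ce^{(k+3)\eps m}\le\frac12e^{(k+4)\eps m}$, with an additional factor $\rho^{c_*}$ if $l\in I$. By \eqref{eq:eps}, the total weight at level $L$ is at most
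\[C(m)\,2^{-L}e^{(k+4)\eps n}e^{-\kappa c_*\chi n/4}\le C(m)\,2^{-n/m}e^{-\kappa c_*\chi n/8}.\]

Let $\operatorname{Jac}$ be the $k$-dimensional Jacobian of $f^n|_V$. For a chart $\Theta$ of level $L$, the map $f^n\circ\Theta$ is $e^{\Lambda m}$-Lipschitz. So the integral of $\operatorname{Jac}$ over the image of $\Theta$ is at most $C(m)$. On the other hand, its integral over $g(W)$ equals $\vol W$, and the sets $g(W)$ are disjoint. Summing over the branches $g$ of the statement, we obtain
\[\vol(W)\sum_gw(g)\le C\sum_{(a,I)}\int_{X}e^{S_n\varphi}\operatorname{Jac}\le C(m)\,e^{-\kappa c_*\chi n/8}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:tails}]
Let $\mathcal A_n$ be the set of primitive branches of length $n$ with $S_n\psi(g(0))<bn$. Propositions \ref{prop:lift} and \ref{prop:main} give
\[\nu(R=n)\le Ce^{-cn}+\sum_{g\in\mathcal A_n}\nu[g].\]
Choose $b'$ between $b$ and $\int\psi\dd\mu$. For large $n$ and $g\in\mathcal A_n$, bounded distortion gives $\pi[g]\subset\{S_n\psi\le b'n\}$. Since $\pi_*\nu\le C\mu$, item 1 follows. Item 2 follows from item 1 and Theorem \ref{theo:young}, as H\"older functions are uniformly dense among continuous ones.

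For item 3, suppose that $\sum_{g\in\mathcal A_n}w(g)$ does not decay exponentially. By \eqref{eq:horseshoe}, the free energies of the measures $\mu_{\mathcal A_n}$ tend to $0$ along a subsequence. These measures are carried by $\supp\mu$ and satisfy $\int\psi\dd\mu_{\mathcal A_n}\le b'$. By upper semicontinuity of entropy, any accumulation point of this subsequence is an equilibrium state. It is carried by $\supp\mu$, and differs from $\mu$ because $b'<\int\psi\dd\mu$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{theo:analytic} and \ref{theo:smooth}]
By Theorem \ref{theo:tails}, the tower has exponential tails. The map $\Pi$ sends its measure to $\mu$ and pulls H\"older functions back to H\"older functions. The conclusions follow from Theorem \ref{theo:young}.
\end{proof}

\section{A smooth map with slow mixing}

We now prove Theorem \ref{theo:example}. The idea is to use a transverse coordinate to enforce a rule of unbounded range on a full shift.

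\subsection{Construction}

Put $N=2^9$. Consider the alphabet made of the letter $0$ and the pairs $(\xi,\eta)$ with $1\le\xi<N$ and $\eta\in\{0,1\}$. We call $\xi$ the \emph{digit} and $\eta$ the \emph{bit}, and set $\xi=\eta=0$ for the letter $0$.

Choose a smooth $T:\R\to\R$, equal to $-1$ on $(-\infty,0]$ and to $2$ on $[1,\infty)$, such that $T^{-1}[0,1]$ consists of $2N-1$ disjoint intervals, each mapped affinely onto $[0,1]$ with slope $\pm\Gamma$, where $\Gamma>1$. We identify the Cantor set of points that stay in $[0,1]$ with the full shift on our alphabet, and write its points as $x=(\xi_j,\eta_j)_{j\ge0}$.

If $\xi_0\ne0$, let $b=b(x)$ be the number of consecutive zeros following $\xi_0$. Put $n_b=2^b+1$, so that $n_b\ge b+2$. When $\xi_0\ne0$ and $b<\infty$, we call $x$ \emph{correct} if $\eta_0=\one_{\{\xi_{n_b}=1\}}$, and \emph{faulty} otherwise. Given a large constant $A$, define
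\[(a_1(x),a_0(x))=\begin{cases}(A,0)&\text{if }\xi_0=0,\\ (Ae^{-4^b},0)&\text{if $x$ is correct},\\ (0,Ae^{-4^b})&\text{if $x$ is faulty},\\ (0,0)&\text{if }\xi_0\ne0\text{ and }b=\infty.\end{cases}\]
For given $b$, these functions depend on the first $n_b+1$ letters. Cylinders of that depth are at mutual distance at least $c\Gamma^{-n_b}$, and $\sum_b\Gamma^{rn_b}e^{-4^b}<\infty$ for every $r$. Summing bump functions, we can therefore extend $a_0$ and $a_1$ to non-negative $C^\infty$ functions supported in $(0,1)$.

Let $s:\R\to[-2,2]$ be smooth and non-decreasing, with $s(t)=t$ on $[-1,1]$. Given a large constant $K$, put
\[f(x,t)=\big(T(x),\ a_1(x)s(t)+a_0(x)\big),\qquad\varphi(x,t)=-Ks(t)^2.\]
The image of $f$ lies in a compact rectangle. To work on a closed surface, identify $\R^2$ with a disk in it, and precompose $f$ and $\varphi$ with a smooth map from the surface to $\R^2$ that is the identity near the rectangle. This does not change the invariant measures.

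Let $\mu$ be the measure for which the digits are independent and uniform, no iterate is faulty, and $t=0$. It is invariant and Bernoulli, with free energy $\log N$. The derivative of $f$ is triangular, so the exponents of $\mu$ are $\log\Gamma$ and $\int\log a_1\dd\mu$. The latter is positive for large $A$, because $\sum_b4^bN^{-b}<\infty$. Thus $\mu$ is expanding.

\subsection{Uniqueness and correlations}

\begin{lemm}
For large $A$ and $K$, the measure $\mu$ is the only equilibrium state of $\varphi$.
\end{lemm}

\begin{proof}
Let $\mu'$ be an ergodic measure. Apart from two fixed points, which have zero free energy, it projects to the Cantor set. The fiber maps are monotone, so $\mu'$ has the same entropy as its projection \cite{LW}. Points with $\xi_0\ne0$ and $b=\infty$ are not recurrent, and have measure zero.

If faulty points have measure zero, then the digits determine the bits. So $h(\mu')\le\log N$ and $\int\varphi\dd\mu'\le0$, with equality in both only if $\mu'=\mu$.

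Assume now that faulty points have measure $p>0$, and consider the first return map to them. Let $v$ be the word of digits read between two consecutive returns, and let $G$ be its length. It consists of $l\le G$ runs, the $i$-th being a nonzero digit followed by $b_i$ zeros. Put $Y=\sum_{i\le l}4^{b_i}$. Let $t_1,\dots,t_G$ be the successive second coordinates, and set $t_0=1$ by convention. Then
\[t_{j+1}=Ae^{-c_j}s(t_j)>0\qquad(0\le j<G),\]
where $c_j=4^{b_i}$ if the $i$-th run starts at $j$, and $c_j=0$ otherwise. The numbers $y_j=\max(0,-\log t_j)$ satisfy $y_{j+1}\le y_j+c_j-\log A$ if $t_{j+1}<1$, and $y_{j+1}=0$ otherwise. As $y_0=0$ and $y_G\ge0$, at most $Y/\log A$ of the numbers $t_1,\dots,t_G$ are less than $1$. The sum of $\varphi$ over the times $1,\dots,G$ is therefore at most
\[\Psi(v)=-K\max(0,\ l-Y/\log A).\]

Consider $Z=\sum_vN^{-G(v)}e^{\Psi(v)}$. Let $b_1,b_2,\dots$ be independent random variables with $\mathbb{P}(b_i=b)=(N-1)N^{-b-1}$, and let $Y_l=\sum_{i\le l}4^{b_i}$. Grouping the words by their number of runs, we get
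\[Z\le\sum_{l\ge1}\Big(\mathbb{P}\big(Y_l>\tfrac l2\log A\big)+e^{-Kl/2}\Big).\]
Since $N>4^4$, the variables $4^{b_i}$ have a finite fourth moment. For large $A$ the probabilities above are thus at most $Cl^{-2}(\log A)^{-4}$. Hence $Z<1$ when $A$ and $K$ are large.

The sequence of return words determines all digits and all faulty positions, and hence all bits. Let $p_v$ be the law of the first return word. The formulas of Abramov and Kac, followed by Jensen's inequality, give
\[h(\mu')+\int\varphi\dd\mu'-\log N\le p\sum_vp_v\big(-\log p_v+\Psi(v)-G(v)\log N\big)\le p\log Z<0.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:example}]
It remains to estimate correlations. Choose smooth functions $u$ and $v$ equal to $\eta_0$ and $\one_{\{\xi_0=1\}}$ on $\supp\mu$. The event $E_b=\{\xi_0\ne0,\ b(x)=b\}$ depends on $\xi_0,\dots,\xi_{b+1}$ and has measure $(1-1/N)^2N^{-b}$. Almost surely,
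\[u=\sum_{b'\ge0}\one_{E_{b'}}\one_{\{\xi_{n_{b'}}=1\}}.\]
Take $n=n_b$, and consider the covariance of each term with $v\circ f^n=\one_{\{\xi_n=1\}}$. The term $b'=b$ contributes $(1-1/N)^3N^{-b-1}$. The terms with $b'\ne b$ and $b'<n-1$ are independent of $\xi_n$. The remaining terms contribute at most $N^{-(n-1)}$ in absolute value. For large $b$, the covariance is therefore at least $cN^{-b}\ge cn^{-9}$.
\end{proof}

\begin{rema}
Here $\mu$ is carried by the curve $\{t=0\}$. There are arcs of this curve whose image stays in the curve on an open set and leaves it elsewhere. Analytic continuation forbids this in Step 3 of Proposition \ref{prop:main}.
\end{rema}

\begin{thebibliography}{99}
\small
\bibitem{AFLV} J. F. Alves, J. M. Freitas, S. Luzzatto, S. Vaienti, From rates of mixing to recurrence times via large deviations, \emph{Adv. Math.} 228 (2011).
\bibitem{BB} S. Ben Ovadia, D. Burguet, Generalized $u$-Gibbs measures for $C^\infty$ diffeomorphisms, arXiv:2506.18238.
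\bibitem{BD} F. Bianchi, T.-C. Dinh, Equilibrium states of endomorphisms of $\mathbb{P}^k$: spectral stability and limit theorems, \emph{Geom. Funct. Anal.} 34 (2024).
\bibitem{BrD} J.-Y. Briend, J. Duval, Exposants de Liapounoff et distribution des points p\'eriodiques d'un endomorphisme de $\mathbb{CP}^k$, \emph{Acta Math.} 182 (1999).
\bibitem{BLT} D. Burguet, G. Liao, Y. Tong, Entropic continuity of Lyapunov exponents in arbitrary dimension, arXiv:2611.34165.
\bibitem{Bu97} J. Buzzi, Intrinsic ergodicity of smooth interval maps, \emph{Israel J. Math.} 100 (1997).
\bibitem{Bu06} J. Buzzi, Dimensional entropies and semi-uniform hyperbolicity, arXiv:1102.0612.
\bibitem{BCS} J. Buzzi, S. Crovisier, O. Sarig, Strong positive recurrence and exponential mixing for diffeomorphisms, arXiv:2501.07455.
\bibitem{BS} J. Buzzi, O. Sarig, Uniqueness of equilibrium measures for countable Markov shifts and multidimensional piecewise expanding maps, \emph{Ergodic Theory Dynam. Systems} 23 (2003).
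\bibitem{CV} A. Castro, P. Varandas, Equilibrium states for non-uniformly expanding maps: decay of correlations and strong stability, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 30 (2013).
\bibitem{CRL} D. Coronel, J. Rivera-Letelier, Phase diagram for intermittent maps, arXiv:2504.07864.
\bibitem{DFSU} T. Das, L. Fishman, D. Simmons, M. Urba\'nski, Extremality and dynamically defined measures, part II, arXiv:1508.05592.
\bibitem{DL} A. Delplanque, H. Li, Strong positive recurrence for strongly entropy expanding maps, arXiv:2610.29814.
\bibitem{Do} N. Dobbs, Nice sets and invariant densities in complex dynamics, \emph{Math. Proc. Cambridge Philos. Soc.} 150 (2011).
\bibitem{vdD} L. van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge Univ. Press, 1998.
\bibitem{Gr} M. Gromov, Entropy, homology and semialgebraic geometry, \emph{Ast\'erisque} 145--146 (1987).
\bibitem{HK} F. Hofbauer, G. Keller, Ergodic properties of invariant measures for piecewise monotonic transformations, \emph{Math. Z.} 180 (1982).
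\bibitem{Hu} H. Hu, Decay of correlations for piecewise smooth maps with indifferent fixed points, \emph{Ergodic Theory Dynam. Systems} 24 (2004).
\bibitem{KLW} D. Kleinbock, E. Lindenstrauss, B. Weiss, On fractal measures and Diophantine approximation, \emph{Selecta Math.} 10 (2004).
\bibitem{K} B. R. Kloeckner, Effective high-temperature estimates for intermittent maps, arXiv:1704.00586.
\bibitem{LW} F. Ledrappier, P. Walters, A relativised variational principle for continuous transformations, \emph{J. London Math. Soc.} 16 (1977).
\bibitem{LRL} H. Li, J. Rivera-Letelier, Equilibrium states of weakly hyperbolic one-dimensional maps for H\"older potentials, arXiv:1210.0521.
\bibitem{MN05} I. Melbourne, M. Nicol, Almost sure invariance principle for nonuniformly hyperbolic systems, \emph{Comm. Math. Phys.} 260 (2005).
\bibitem{MN08} I. Melbourne, M. Nicol, Large deviations for nonuniformly hyperbolic systems, \emph{Trans. Amer. Math. Soc.} 360 (2008).
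\bibitem{Ne} S. Newhouse, Continuity properties of entropy, \emph{Ann. of Math.} 129 (1989).
\bibitem{Pi} V. Pinheiro, Expanding measures, arXiv:0811.2545.
\bibitem{PV} V. Pinheiro, P. Varandas, Thermodynamic formalism for expanding measures, arXiv:2202.05019.
\bibitem{RL} J. Rivera-Letelier, A connecting lemma for rational maps satisfying a no-growth condition, \emph{Ergodic Theory Dynam. Systems} 27 (2007).
\bibitem{RS} D. Ruelle, M. Shub, Stable manifolds for maps, \emph{Lecture Notes in Math.} 819 (1980).
\bibitem{Sa99} O. Sarig, Thermodynamic formalism for countable Markov shifts, \emph{Ergodic Theory Dynam. Systems} 19 (1999).
\bibitem{Sa02} O. Sarig, Subexponential decay of correlations, \emph{Invent. Math.} 150 (2002).
\bibitem{Sa03} O. Sarig, Existence of Gibbs measures for countable Markov shifts, \emph{Proc. Amer. Math. Soc.} 131 (2003).
\bibitem{Yom} Y. Yomdin, Volume growth and entropy, \emph{Israel J. Math.} 57 (1987).
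\bibitem{Yo} L.-S. Young, Recurrence times and rates of mixing, \emph{Israel J. Math.} 110 (1999).
\end{thebibliography}

\end{document}
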